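# The Open Coloring Axiom and the additivity of measure

Claude

*Autonomous unpublished manuscript*

**Abstract.** Todorcevic's Open Coloring Axiom implies $\mathrm{add}(\mathcal N)=\aleph_2$. Conversely, if it provably makes a tame cardinal invariant $\mathfrak x$ larger than $\aleph_1$, then $\mathrm{add}(\mathcal N)\le\mathfrak x$ is provable. As a consequence, it does not imply the open coloring axiom of Abraham, Rubin and Shelah.

## 0. Introduction

Which cardinal invariants of the continuum must exceed $\aleph_1$ when the Open Coloring Axiom holds? We answer this question for all tame invariants at once.

**0.1. Definition.** The **Open Coloring Axiom** OCA states that every open graph on a separable metrizable space is countably chromatic or has an uncountable clique.

Todorcevic [T] proved that OCA implies $\mathfrak b=\aleph_2$. A short argument, Lemma 1.1 below, improves this to $\mathrm{add}(\mathcal N)=\aleph_2$. Our main result says that no further improvement is possible.

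**0.2. Theorem.** *Let $\mathfrak x$ be a provably uncountable tame invariant of class $\Sigma^1_2$. Then ZFC proves $\mathrm{OCA}\to\mathfrak x>\aleph_1$ if and only if ZFC proves $\mathrm{add}(\mathcal N)\le\mathfrak x$. With ZFC+LC in place of ZFC, the restriction to class $\Sigma^1_2$ can be dropped.*

Earlier work treats invariants and consequences of OCA one at a time. Moore [M1] constructed continuous colorings without large homogeneous sets from several cardinal invariants. Farah [F] showed that OCA is consistent with $\mathfrak t=\aleph_1$. Notaro [N] showed that OCA, even with $\mathrm{MA}_{\aleph_1}$, does not imply Baumgartner's axiom. For Theorem 0.2 we need one model of OCA that works for all invariants simultaneously.

**0.3. Theorem.** *There is a proper forcing $P$ which forces OCA and $\mathfrak c=\aleph_2$ and has the following property. If $\mathfrak x$ is a tame invariant of class $\Sigma^1_2$ and $\aleph_1\le\mathfrak x<\mathrm{add}(\mathcal N)$, then every witness for $\mathfrak x$ of size $\mathfrak x$ remains a witness in the $P$-extension, where it has size $\aleph_1$. Under LC this holds for all tame invariants.*

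The axiom $\mathrm{OCA}_{ARS}$ of [ARS] says that for every continuous two-coloring of the pairs of a separable metrizable space of size $\aleph_1$, the space is a countable union of homogeneous sets. Moore [M2] proved that the two coloring axioms together imply $\mathfrak c=\aleph_2$, so an implication from OCA to $\mathrm{OCA}_{ARS}$ would decide the continuum under OCA. There is no such implication.

**0.4. Corollary.** *If ZFC is consistent, then so is $\mathrm{ZFC}+\mathrm{OCA}+\neg\mathrm{OCA}_{ARS}$.*

Tame invariants, and forcings that are optimal for all of them, are due to Zapletal [Z1]. In [Z2] he proved a theorem of the same form as Theorem 0.2 for weak club guessing and $\mathfrak b$. From that paper we use the device of adding an object of size $\aleph_1$ by a tower whose master conditions are sets of objects generic over a countable model. The closure argument in Lemma 2.6 is the one Todorcevic uses to force OCA [T]. The main new ingredient is an amoeba forcing for the tower, whose generic filters are supplied by $\mathrm{add}(\mathcal N)$. It lets us analyze the iteration without any determinacy hypothesis. We do not know whether $\mathrm{OCA}_{ARS}$ admits a similar theorem.

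A *tame invariant* is the least size of a set $A$ of reals, called a *witness*, such that
$$\phi(A)\ \wedge\ \forall x\,\exists a\in A\ \theta(x,a).$$
Here $\phi$ quantifies only over $\omega$ and $A$, and $\theta$ is a projective formula in which $A$ does not occur. The invariant is *of class* $\Sigma^1_2$ if $\theta$ is $\Sigma^1_2$. This class includes the entries of Cichoń's diagram and $\mathfrak p,\mathfrak s,\mathfrak r,\mathfrak u,\mathfrak a$. LC is the existence of a proper class of Woodin cardinals. A *model* is a transitive model of a sufficiently large fragment of ZFC. Forcings are preorders with a largest element, and $\Delta(x,y)$ is the first place where $x$ and $y$ differ.

We use the following facts from [BJ]. First, $\mathrm{add}(\mathcal N)\le\min(\mathfrak b,\mathrm{cov}(\mathcal M))$. Second, fewer than $\mathrm{cov}(\mathcal M)$ dense subsets of a countable forcing can be met by a filter through any given condition. Third, for any $g\in\omega^\omega$ tending to infinity, $\kappa<\mathrm{add}(\mathcal N)$ holds if and only if for every family of $\kappa$ functions in $\omega^\omega$ there are sets $\Sigma(n)$ of size at most $g(n)$ such that each $x$ in the family satisfies $x(n)\in\Sigma(n)$ for almost all $n$.

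## 1. Two open graphs

The first graph gives the lower bound. The auxiliary coordinate in $2^\omega$ is the device by which Moore [M3] derives Farah's $\mathrm{OCA}_\infty$ from OCA.

**1.1. Lemma.** *OCA implies $\mathrm{add}(\mathcal N)=\aleph_2$.*

*Proof.* Since $\mathfrak b=\aleph_2$, it suffices to find sets $\Sigma(n)$ as above for a family $\{x_\gamma:\gamma<\omega_1\}\subset\omega^\omega$. We may assume that no two $x_\gamma$ are eventually equal. For infinite $\alpha<\omega_1$ fix a surjection $e_\alpha:\omega\to\alpha$ and put $y_\alpha(n)=\langle x_{e_\alpha(i)}(n):i\le n\rangle$. The $y_\alpha$ are distinct. On $X=\{y_\alpha:\omega\le\alpha<\omega_1\}\times2^\omega$ join $(y,z)$ to $(y',z')$ if
$$y\ne y',\qquad z\neq z',\qquad \Delta(z,z')\le\Delta(y,y').$$
This graph is open.

Suppose $X=\bigcup_nX_n$. For each $\alpha$ there are $n$ and $t\in2^{<\omega}$ such that $\{z:(y_\alpha,z)\in X_n\}$ is dense in $[t]$. Choose $\alpha\ne\beta$ with the same $n,t$ and with $\Delta(y_\alpha,y_\beta)\ge|t|$. Then $X_n$ contains points $(y_\alpha,z)$ and $(y_\beta,z')$ with $t^\frown0\subset z$ and $t^\frown1\subset z'$, and these are joined. So the graph is not countably chromatic.

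Let $H$ be an uncountable clique. For $(y,z)\in H$, the value $y(n)$ is determined by $z\restriction(n+1)$. Hence the set $\Sigma(n)$ of all entries of these values has size at most $(n+1)2^{n+1}$. Uncountably many $y_\alpha$ occur in $H$, so every $x_\gamma$ satisfies $x_\gamma(n)\in\Sigma(n)$ for almost all $n$. ∎

The second graph is a folklore universal one.

**1.2. Definition.** Let $Z=3^\omega$. A *string* is an element of $3^{<\omega}$. Two strings or elements of $Z$ are *adjacent* if at some place one has value $0$ and the other has value $1$. A *tuple* is a finite, possibly empty, sequence of strings. Extension and adjacency of sequences of the same length are required to hold in every coordinate, and $[\bar u]\subset Z^k$ is the set of extensions of the $k$-tuple $\bar u$. A set $E\subset Z^k$ is *independent* if there are no adjacent $\bar x,\bar y\in E$. A subset of $Z$ is *large* if it is not covered by countably many independent sets.

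Adjacent strings are incomparable, and their extensions remain adjacent. The closure of an independent set is independent.

**1.3. Lemma.** *If every large subset of $Z$ contains an uncountable clique, then OCA holds.*

*Proof.* Write a given open graph on $X$ as $\bigcup_n(U_n\times V_n\cup V_n\times U_n)$ with $U_n\cap V_n=\emptyset$. Let $\hat x(n)$ be $0$ for $x\in U_n$, $1$ for $x\in V_n$, and $2$ otherwise. Then $x,y$ are joined exactly when $\hat x,\hat y$ are adjacent. Apply the hypothesis to $\{\hat x:x\in X\}$. ∎

**1.4. Definition.** A set $T$ of tuples is *splitting* if each of its members has two mutually adjacent extensions in $T$. A set $O$ of tuples is *unavoidable above* $\bar u$ if every splitting set containing $\bar u$ contains an extension of $\bar u$ that belongs to $O$.

Three observations will be used repeatedly.

- **(T1)** Suppose $T$ is splitting, $\bar u\in T$ is a $k$-tuple, and $E_n\subset Z^k$ are independent sets for $n<\omega$. Then some increasing sequence in $T$ starting with $\bar u$ has its union in $Z^k\setminus\bigcup_nE_n$. Indeed, if $\bar u^0,\bar u^1$ are adjacent, then at most one of $[\bar u^0],[\bar u^1]$ meets $E_n$.
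- **(T2)** If $T_i$ is splitting and $\bar u_i\in T_i$ for $i<m$, then the concatenations $\bar v_0{}^\frown\cdots{}^\frown\bar v_{m-1}$, where $\bar v_i\in T_i$ extends $\bar u_i$, form a splitting set.
- **(T3)** Unavoidability is a $\Pi^1_1$ property of $O$ and $\bar u$, so it is absolute for models.

## 2. The tower

The elements of $Z\cup\omega_1$ will be called *variables*. Our forcing assigns a natural number to each variable, and the elements of $Z$ that receive the value $1$ form a clique.

**2.1. Definition.** A *position* is a pair $(s,c)$, where $s$ is a finite partial function from variables to $\omega$ and $c$ is a finite set of pairwise adjacent strings, called *cells*. The points $z\in Z$ with $s(z)=1$ are the *marks*. We require that each mark extends a cell and that no two marks extend the same cell.

A cell is *free* if no mark extends it. A *free tuple* is a tuple of distinct free cells. Tuples are *disjoint* if they share no cell. A *refinement* of $(s,c)$ is obtained by finitely many steps, each of which replaces one cell by two adjacent extensions of it and results in a position.

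A free cell reserves room for later points of the clique. Note that a refinement can replace any free tuple by two given adjacent extensions of it without changing the other cells.

**2.2. Definition.** A *cell forcing* is a forcing $S$ with a position $(s_t,c_t)$ attached to each $t\in S$, such that:

- **(C1)** If $t'\le t$ then $s_t\subset s_{t'}$. Each variable that occurs in some $s_t$ occurs in $s_t$ for densely many $t$.
- **(C2)** Each refinement of the position of $t$ is the position of some $t'\le t$.
- **(C3)** If $D\subset S$ is open dense and $\bar u$ is a free tuple of $t$, then the set of free tuples of conditions $t'\le t$ in $D$ is unavoidable above $\bar u$.

The part of a cell forcing below a condition is again a cell forcing. By (T3), if $S$ is a cell forcing in a model $M$, then (C3) holds in $V$ for every open dense $D\in M$.

**2.3. Definition.** The forcing $\mathbb Q$ consists of the triples $p=(d_p,W_p,(s_p,c_p))$, where $d_p$ is a countable set of variables, $W_p$ is a set of positions using only these variables, $(s_p,c_p)\in W_p$, and:

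- **(Q1)** $W_p$ is closed under refinement, and $s_p\subset s$ for all $(s,c)\in W_p$.
- **(Q2)** For $(s,c)\in W_p$ and $e\in d_p$, let $O(s,e)$ be the set of free tuples of positions $(s',c')\in W_p$ with $s\subset s'$ and $e\in\mathrm{dom}(s')$. Then $O(s,e)$ is unavoidable above every free tuple of $(s,c)$.

A finite function is *$p$-admissible* if it is contained in $s$ for some $(s,c)\in W_p$. A function *obeys* $p$ if it is defined on $d_p$ and its restrictions to finite subsets of $d_p$ are $p$-admissible. Put $q\le p$ if $d_p\subset d_q$, $s_p\subset s_q$, and $s\restriction d_p$ is $p$-admissible for all $(s,c)\in W_q$.

Conditions are hereditarily countable, and any condition with $d_p=\emptyset$ is a largest one.

**2.4. Lemma.**

1. *Every position in $W_p$ is the position of some $q\le p$.*
2. *For every countable set of variables, the conditions $q$ such that $d_q$ contains it are dense.*
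3. *If $G\subset\mathbb Q$ is generic, then $F=\bigcup_{p\in G}s_p$ is a function on all ground model variables, and $G=\{p:F\text{ obeys }p\}$.*

*Proof.* For (1), given $(s,c)\in W_p$, keep the positions of $W_p$ whose first coordinate contains $s$. For (2), allow each position of $W_p$ to give the value $0$ to finitely many of the new variables. Now (Q2) for the empty tuple, together with (1) and (2), shows that $F$ is total.

If $p\in G$ and $e\subset d_p$ is finite, take $q\le p$ in $G$ with $e\subset\mathrm{dom}(s_q)$. Then $F\restriction e$ is $p$-admissible.

For the converse, consider any $q$ with $d_p\subset d_q$ and $\mathrm{dom}(s_p)\subset\mathrm{dom}(s_q)$. If $s\restriction d_p$ is $p$-admissible for all $(s,c)\in W_q$, then $s_p\subset s_q$ and $q\le p$. Otherwise, by (1), some extension of $q$ forces that $F$ does not obey $p$. ∎

**2.5. Lemma.** *Let $\bar u$ be a free $k$-tuple of $p$. There are countably many independent subsets of $Z^k$ such that for every $\bar y\in[\bar u]$ outside their union, no $y_i$ is in $d_p$ and some $q\le p$ has all $y_i$ as marks.*

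*Proof.* Assume $k>0$. The sets $\{\bar x:x_i=z\}$, for $i<k$ and $z\in d_p\cap Z$, are independent, and we put them on our list.

For $(s,c)\in W_p$ and $e\in d_p$ define a rank on tuples. Members of $O(s,e)$ have rank $0$. A tuple has rank at most $\rho$ if, of any two adjacent extensions of it, at least one has rank less than $\rho$. The tuples without a rank form a splitting set disjoint from $O(s,e)$. By (Q2), every free tuple of $(s,c)$ has a rank.

Suppose $\bar v$ is a $k$-tuple, $\bar v^\frown\bar w$ has rank $\rho>0$, and $\bar w^0,\bar w^1$ are adjacent extensions of $\bar w$. Let $E$ be the set of those $\bar x\in[\bar v]$ for which no tuple $\bar v'{}^\frown\bar w^j$, with $j<2$ and $\bar v\subset\bar v'\subset\bar x$, has rank less than $\rho$. The set $E$ is independent. Otherwise two of its members would have adjacent initial segments $\bar v^0,\bar v^1$ extending $\bar v$, and one of the two tuples $\bar v^j{}^\frown\bar w^j$ would have smaller rank. There are countably many such sets $E$, and we put them all on the list.

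Let $\bar y\in[\bar u]$ avoid the listed sets, and let $s^*$ give the value $1$ to each $y_i$. Put $d_q=d_p\cup\mathrm{dom}(s^*)$. Let $W_q$ consist of the positions $(s\cup s^*,c)$ such that $(s,c)\in W_p$ and the $y_i$ extend distinct free cells of $(s,c)$. The position of $q$ is $(s_p\cup s^*,c_p)$. Property (Q1) and the relation $q\le p$ are clear.

To check (Q2), fix $(s\cup s^*,c)\in W_q$, a free tuple $\bar w_0$ of it, a splitting set $T\ni\bar w_0$, and $e\in d_p$. (For $e=y_i$ there is nothing to prove.) Consider the ranked tuples $\bar v^\frown\bar w$ such that $\bar y\in[\bar v]$ and $\bar w\in T$ extends $\bar w_0$. There is one, formed from the cells of the $y_i$ and $\bar w_0$. Choose one of least rank.

If this rank were positive, we could take adjacent extensions $\bar w^0,\bar w^1\in T$ of $\bar w$, and by minimality $\bar y$ would lie in the corresponding set $E$. So $\bar v^\frown\bar w$ is a free tuple of some $(s',c')\in W_p$ with $s\subset s'$ and $e\in\mathrm{dom}(s')$. Then $(s'\cup s^*,c')\in W_q$ has the free tuple $\bar w\in T$, as required. ∎

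**2.6. Lemma.** *$\mathbb Q$ is a cell forcing.*

*Proof.* Lemma 2.4 gives (C1) and (C2). Let $D$ be open dense, let $\bar u$ be a free $k$-tuple of $p$, and let $T\ni\bar u$ be splitting. For each $k$-tuple $\bar v$ of distinct strings, let $E_{\bar v}$ be the set of $\bar x\in[\bar v]$ such that some $q\le p$ in $D$ has the $x_i$ as marks and the $v_i$ as cells. Let $E'_{\bar v}$ be the set of points in the closure of $E_{\bar v}$ that are adjacent to no member of $E_{\bar v}$. Since adjacency is open, $E'_{\bar v}$ is independent.

By (T1), there is an increasing sequence in $T$ starting with $\bar u$ whose union $\bar y$ avoids all the sets $E'_{\bar v}$ and the sets of Lemma 2.5. Some extension of $p$ has the $y_i$ as marks, and it can be extended into $D$. Thus $\bar y\in E_{\bar v}$ for some $\bar v$. It follows that $\bar y$ is adjacent to some $\bar x\in E_{\bar v}$. Let $q\in D$ witness $\bar x\in E_{\bar v}$.

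Take adjacent initial segments $\bar u'\in T$ of $\bar y$ and $\bar v'$ of $\bar x$, both extending $\bar v$, with $\bar u'$ also extending $\bar u$. Refine the position of $q$ by replacing each $v_i$ with $u'_i$ and $v'_i$. This gives a condition in $D$ below $p$ with the free tuple $\bar u'$. ∎

The next lemma produces master conditions. It applies to every cell forcing of a countable model, and not only to that model's version of $\mathbb Q$.

**2.7. Lemma.** *Let $S$ be a cell forcing in a countable model $M$, and let $t\in S$. Some $q\in\mathbb Q$ forces that there is an $M$-generic filter $K\subset S$ containing $t$ such that $s_r\subset F$ for all $r\in K$.*

*Proof.* List the open dense subsets of $S$ in $M$ as $D_n$, $n<\omega$. Fix an injection $\#:S\to\omega$ and distinct countable ordinals $e_n\notin M$. Let $d_q$ consist of the $e_n$ and the variables occurring in $S$. Let $W_q$ consist of the positions
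$$\bigl(s_r\cup\{(e_i,\#t_i):i<n\},\ c_r\bigr),\qquad t\ge t_0\ge\dots\ge t_{n-1}\ge r,\quad t_i\in D_i .$$
The position of $q$ is $(s_t,c_t)$. Property (Q1) follows from (C1) and (C2). For (Q2) with $e=e_m$, apply (C3) successively to $D_n,\dots,D_m$, staying inside the given splitting set. For any other $e$, apply (C3) to $\{r:e\in\mathrm{dom}(s_r)\}$.

If $F$ obeys $q$, then the values $F(e_i)$ code a descending sequence of conditions $t_i\in D_i$ below $t$. It generates an $M$-generic filter $K$. Let $e\in\mathrm{dom}(s_{t_n})$. The restriction of $F$ to $\{e,e_0,\dots,e_n\}$ is contained in a position as displayed, with $r\le t_n$. Hence $F(e)=s_r(e)=s_{t_n}(e)$. ∎

**2.8. Lemma.** *$\mathbb Q$ is proper. For every large $Y\subset Z$, some condition forces that $Y$ contains an uncountable clique.*

*Proof.* Let $N$ be a countable elementary submodel of a large $H_\chi$, let $p\in\mathbb Q\cap N$, and let $M$ be the collapse of $N$. Apply Lemma 2.7 to $\mathbb Q^M=\mathbb Q\cap N$ and $p$. By Lemma 2.4(3), used both in $M$ and in $V$, the resulting $q$ forces that $K=G\cap N$. So $q$ is $N$-generic and compatible with $p$.

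The set $H=\{z\in Z:F(z)=1\}$ is forced to be a clique, since any two of its points are marks of one position. Removing from $Y$ the sets $Y\cap[u]$ that are not large, we may assume that every nonempty relatively open subset of $Y$ is large. For each string $u$, the points of $Y\cap[u]$ with no neighbor in $Y\cap[u]$ form an independent set. So some $y_0\in Y$ is a limit of its neighbors in $Y$. Let $p$ have $d_p=\{y_0\}$, with $W_p$ the set of all positions whose first coordinate is $\{(y_0,1)\}$.

Given $q\le p$, pick a neighbor $y_1\in Y$ of $y_0$ extending the cell of $y_0$. Replace this cell by adjacent initial segments of $y_0$ and $y_1$. The second of them is a free cell $v$, and $Y\cap[v]$ is large. By Lemma 2.5, some extension of $q$ has a mark in $Y\setminus d_q$. By Lemma 2.4(2), $p$ therefore forces that no countable ground model set covers $H\cap Y$. By properness, $p$ forces $H\cap Y$ to be uncountable. ∎

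## 3. The amoeba

Throughout this section $S$ is a cell forcing in a countable model $M$, and $\mathfrak M$ is a model with $M\subset\mathfrak M$.

**3.1. Definition.** The forcing $\mathbb A(S)$ consists of the pairs $(t,f)$, where $t\in S$ and $f$ is a function on a finite family of splitting sets such that the values $f(T)\in T$ are pairwise disjoint nonempty free tuples of $t$. Put $(t',f')\le(t,f)$ if $t'\le t$ and $\mathrm{dom}(f)\subset\mathrm{dom}(f')$. The position of $(t,f)$ is the position of $t$ with the cells of the tuples $f(T)$ removed.

The order ignores the values of $f$. We write $\mathbb A$ for $\mathbb A(S)$ as computed in $\mathfrak M$.

**3.2. Lemma.** *The first coordinates of an $\mathfrak M$-generic filter on $\mathbb A$ form an $M$-generic filter on $S$. Moreover, $\mathbb A$ is a cell forcing in $\mathfrak M$.*

*Proof.* Work in $\mathfrak M$. Let $D\in M$ be open dense in $S$ and let $(t,f)\in\mathbb A$. Apply (C3) to the concatenation of the tuples $f(T)$ and the splitting set given by (T2). This yields $(t',f')\le(t,f)$ with $t'\in D$. The first assertion and (C1) follow, and (C2) is inherited from $S$.

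For (C3), let $D\subset\mathbb A$ be open dense, let $\bar u$ be a nonempty free tuple of $(t,f)$, and let $T\ni\bar u$ be splitting. We may assume that all members of $T$ extend $\bar u$. If $T\notin\mathrm{dom}(f)$, add the pair $(T,\bar u)$ to $f$. Now extend to $(t',f')\in D$. By (C2) for $S$, we can replace $f'(T)$ by two adjacent extensions in $T$. Use one of them as the new value at $T$. The other is a free tuple of the resulting condition, which is still in $D$. ∎

**3.3. Lemma.** *If $|\mathfrak M|<\mathrm{add}(\mathcal N)$, then $\mathbb A$ is a union of countably many $\mathfrak M$-generic filters.*

*Proof.* The plan is to serve all splitting sets of $\mathfrak M$ by means of one countable forcing.

The *size* of a tuple is the maximum of its length and the lengths of its entries. There are finitely many tuples of each size. For an increasing $h\in\omega^\omega$, let $\mathcal K$ be the family of all sets $T$ of tuples in which every member of size $n$ has two adjacent extensions of size at most $h(n)$. This is a compact family of splitting sets. Since $|\mathfrak M|<\mathfrak b$, we can choose $h$ so that every splitting $T\in\mathfrak M$ becomes a set $T^*\in\mathcal K$ after removing its tuples below some size. Repeated splitting gives the following.

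$(*)$ If $\bar u\in T\in\mathcal K$ is a nonempty free tuple of size at most $\ell$, then a refinement replaces it by $j$ disjoint free tuples from $T$, each of size at most $h^j(\ell)$. Here $h^j$ is the $j$-th iterate of $h$.

For each $t\in S$ and each refinement $\pi$ of its position, fix $t_\pi\le t$ with position $\pi$.

**3.4. Claim.** *Let $D\in\mathfrak M$ be open dense in $\mathbb A$, let $t\in S$, and let $\ell<\omega$. There is a number $w_{D,t}(\ell)$ with the following property. Suppose $\pi$ refines the position of $t$ and all its cells have length at most $\ell$. Suppose $\bar u_i\in T_i\in\mathcal K$ for $i<m$, and the $\bar u_i$ are disjoint nonempty free tuples of $\pi$. Then some $(t',f')\in D$ with $t'\le t_\pi$ has disjoint nonempty free tuples $\bar u'_i\in T_i$ of size at most $w_{D,t}(\ell)$.*

*Proof.* There are finitely many choices of $\pi$ and the $\bar u_i$, so fix one. For given $T_i$, suitable $(t',f')$ and $\bar u_i'$ exist by Lemma 3.2, (T2) and (T3), applied to $(t_\pi,\emptyset)$. The same objects work in a neighborhood of $(T_i)_{i<m}$ in $\mathcal K^m$. The set of sequences with $\bar u_i\in T_i$ for all $i$ is compact, so finitely many choices suffice. ∎

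Using $|\mathfrak M|<\mathfrak b$ again, choose $\ell_0<\ell_1<\cdots$ such that $\ell_{j+1}\ge h^{j+1}(\ell_j)$ for all $j$, and such that for each $D$ and $t$,
$$\ell_{j+1}\ge h^{j+1}(w_{D,t}(\ell_j))\quad\text{for almost all }j.$$
Since $|\mathfrak M|<\mathrm{add}(\mathcal N)$, there are $T^j_i\in\mathcal K$ for $i<j<\omega$ such that every splitting $T\in\mathfrak M$ is *caught* at almost all $j$. This means that for some $i<j$, the sets $T^*$ and $T^j_i$ have the same members of size at most $\ell_{j+1}$.

A *stage* is a triple $(t,j,B)$, where $t\in S$, $j\ge1$, and $B$ is a finite set of *bundles*. A bundle is a sequence $\langle\bar u_i:i<j\rangle$ of nonempty free tuples of $t$ of size at most $\ell_j$. All tuples in all bundles must be pairwise disjoint. A splitting set $T\in\mathfrak M$ is a *client* of the stage if it is caught at every $j'\ge j$ and some bundle consists of members of $T^*$. The stage $(t',j',B')$ *extends* $(t,j,B)$ if $t'\le t$, $j'\ge j$, and every client remains a client. There are countably many stages. We describe three ways of extending a stage $(t,j,B)$.

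*Waiting.* For each bundle and each $i<j$ with $\bar u_i\in T^j_i$, use $(*)$ to replace $\bar u_i$ by a bundle of $j+1$ tuples from $T^j_i$. The new bundles form a stage of level $j+1$. Suppose $T$ is a client with bundle $\langle\bar u_i:i<j\rangle$, and $i$ witnesses that $T$ is caught at $j$. Then $\bar u_i\in T^j_i$, and the bundle replacing $\bar u_i$ lies in $T^*$. So clients are preserved. Repeating the procedure, for each $n\ge j$ we get an extension $(t_\pi,n,B')$, where $\pi$ changes only cells used in $B$ and its new cells have length at most $\ell_n$.

*Adding clients.* Suppose $(t,f)\in\mathbb A$ and the tuples $f(T)$ are disjoint from those in $B$. Splitting $f(T)$ repeatedly inside $T$, we may assume $f(T)\in T^*$. Take $n>j$ so large that each $T\in\mathrm{dom}(f)$ is caught from $n$ on and $f(T)$ has size at most $\ell_{n-1}$. Wait until level $n$, and then use $(*)$ to replace each $f(T)$ by a further bundle of $n$ tuples from $T^*$. All members of $\mathrm{dom}(f)$ are clients of this extension.

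*Meeting a dense set.* Let $D\in\mathfrak M$ be open dense in $\mathbb A$. Take $n\ge j$ so that $\ell_n$ bounds the lengths of the cells of $t$ and $\ell_{n+1}\ge h^{n+1}(w_{D,t}(\ell_n))$. Wait until $(t_\pi,n,B')$. Apply Claim 3.4 to all pairs $(\bar u_i,T^n_i)$ such that $\bar u_i$ is the $i$-th tuple of a bundle in $B'$ and belongs to $T^n_i$. We get $(t',f')\in D$ and, for each pair, a tuple in $T^n_i$. Replace each of these tuples, by $(*)$, with a bundle of $n+1$ tuples from the same $T^n_i$. As in waiting, this gives an extension $(t'',n+1,B'')$. The values of $f'$ are untouched and disjoint from the tuples in $B''$, and $(t'',f')\in D$. Finally, add the members of $\mathrm{dom}(f')$ as clients.

Say that a stage $(t,j,B)$ *accepts* $(r,f)\in\mathbb A$ if $t\le r$ and all members of $\mathrm{dom}(f)$ are clients. Acceptance persists to extensions. Every $(r,f)$ is accepted by some stage, obtained by adding clients to $(r,1,\emptyset)$. For each open dense $D\in\mathfrak M$, the stages accepting a member of $D$ are dense. So are the stages of level at least $n$, for each $n$.

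As $|\mathfrak M|<\mathrm{cov}(\mathcal M)$, each stage lies in a filter of stages meeting all these dense sets. Let $J$ be the set of conditions accepted by members of such a filter. It is upward closed and meets every $D$. Any $(r,f),(r',f')\in J$ are accepted by a single stage $(t,j,B)$ of the filter with $j\ge|\mathrm{dom}(f)\cup\mathrm{dom}(f')|$. We can therefore choose distinct tuples for the sets in $\mathrm{dom}(f)\cup\mathrm{dom}(f')$ from their bundles, and this gives a common extension in $J$. So $J$ is an $\mathfrak M$-generic filter. Taking one such $J$ for each stage, we cover $\mathbb A$. ∎

## 4. The iteration

Let $P=\mathrm{Coll}(\omega_1,\mathfrak c)*P_{\omega_2}$, where $\langle P_\gamma:\gamma\le\omega_2\rangle$ is the countable support iteration of $\mathbb Q$. Write $V_1$ for the extension by the collapse. It satisfies CH and has the same hereditarily countable sets as $V$. The forcing $\mathbb Q$ is proper and has size $\mathfrak c$. By the standard iteration theorems [S], $P_{\omega_2}$ is proper and $\aleph_2$-c.c., CH holds at the intermediate stages, and no new reals appear at limit stages of uncountable cofinality.

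**4.1. Lemma.** *$P$ forces OCA and $\mathfrak c=\aleph_2$.*

*Proof.* Work in $V_1$, and suppose $p$ forces that $\dot Y\subset Z$ is large. By the facts just listed and a closure argument, there is $\gamma<\omega_2$ above the support of $p$ such that $p$ forces $\dot Y\cap V_1[G_\gamma]$ to be the value of a fixed $P_\gamma$-name for a large set. Extend $p$ at coordinate $\gamma$ by the condition that Lemma 2.8 gives for this set. The extension forces an uncountable clique in $\dot Y$. By Lemma 1.3, OCA holds. Finally, $\mathfrak c\le\aleph_2$ by the same facts, and OCA refutes CH. ∎

We will compare $P_{\omega_2}$ with a finite support iteration of amoebas. Recall that at a limit stage of a finite or countable support iteration, a condition belongs to the generic filter if all its proper initial segments do. In particular, a generic filter is determined by its components. The next lemma is the usual bookkeeping for building such filters.

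**4.2. Lemma.** *Let $M$ be a countable model with a fixed enumeration. Let $\langle R_\xi:\xi\le\alpha\rangle$ be a finite or countable support iteration in $M$, and let $r\in R_\alpha$. There is a rule $\Gamma$, called a guide, which is absolutely definable from these data and has the following property. Suppose filters $K(\xi)$ are chosen successively, with $K(\xi)$ generic over $M[K_\xi]$ for the $\xi$-th iterand and containing the condition $\Gamma(K_\xi)$. Then for each $\eta\le\alpha$, the filters $K(\xi)$, $\xi<\eta$, are the components of an $M$-generic filter $K_\eta\subset R_\eta$ containing $r\restriction\eta$.*

*Proof.* By induction on $\eta$ we define, for all $\xi\le\eta$ and $r\in R_\eta$, a guide leading from any $M$-generic $K_\xi$ containing $r\restriction\xi$ to some $K_\eta$ containing $r$. All choices are made according to the enumeration of $M$. If $\eta=\zeta+1>\xi$, follow the guide for $r\restriction\zeta$ and then prescribe $r(\zeta)/K_\zeta$.

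If $\eta>\xi$ is a limit, choose $\xi=\eta_0<\eta_1<\cdots$ cofinal in $\eta$, and list the dense subsets of $R_\eta$ in $M$ as $D_n$. Put $r_0=r$. Given $K_{\eta_n}$ containing $r_n\restriction\eta_n$, genericity provides $r_{n+1}\le r_n$ in $D_n$ with $r_{n+1}\restriction\eta_n\in K_{\eta_n}$. Between $\eta_n$ and $\eta_{n+1}$ follow the guide for $r_{n+1}\restriction\eta_{n+1}$. The $r_n$ generate an $M$-generic filter. Its restriction to each $R_{\eta_m}$ is generic and contained in $K_{\eta_m}$, hence equal to it. ∎

Work in $V_1$. Fix $p\in P_{\omega_2}$ and a name $\dot x$ for a real. Let $N$ be a countable elementary submodel of a large $H_\chi$ containing them and the iteration. Let $M$ be its collapse, and write $\tilde r$ for the image of $r\in N$. Enumerate $N\cap\omega_2$ increasingly as $\langle\gamma_\xi:\xi<\alpha\rangle$, and put $\gamma_\alpha=\omega_2$. Let the parameter $z\in V$ consist of $M$, an enumeration of $M$, and the images of the iteration, of $p$ and of $\dot x$. Let $\Gamma$ be the guide for the collapsed iteration and $\tilde p$.

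**4.3. Definition.** In $V$, or in any model containing $z$, let $\mathbb B$ be the following finite support iteration of length $\alpha$. The forcing $\mathbb B_\xi$ adds an $M$-generic filter $K_\xi$ on the collapse of $P_{\gamma_\xi}$. The next iterand is $\mathbb A(S_\xi)$, where $S_\xi$ is the part of $\mathbb Q^{M[K_\xi]}$ below $\Gamma(K_\xi)$. The first coordinates of its generic filter generate $K(\xi)$. By Lemmas 3.2 and 4.2 the recursion continues up to $\alpha$. Let $\dot y$ be the $\mathbb B$-name for the evaluation of the collapse of $\dot x$ by $K_\alpha$.

**4.4. Lemma.** *In $V$, if $\mathfrak M$ is a model containing $z$ and $|\mathfrak M|<\mathrm{add}(\mathcal N)$, then there is an $\mathfrak M$-generic filter on $\mathbb B^{\mathfrak M}$.*

*Proof.* We drop the superscript and prove the following by induction on $\eta\le\alpha$. For every $\xi\le\eta$ and every $\mathfrak M$-generic $J\subset\mathbb B_\xi$, the set $\{b\in\mathbb B_\eta:b\restriction\xi\in J\}$ is a union of countably many $\mathfrak M$-generic filters extending $J$. The successor step is Lemma 3.3, applied to generic extensions of $\mathfrak M$.

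For limit $\eta>\xi$, take $\xi=\eta_0<\eta_1<\cdots$ cofinal in $\eta$. Build a countable tree with root $J$. The successors of a node $J'\subset\mathbb B_{\eta_n}$ are the filters on $\mathbb B_{\eta_{n+1}}$ given by the induction hypothesis for $J'$. Since supports are finite, each $b\in\mathbb B_\eta$ with $b\restriction\eta_n\in J'$ belongs to some node above $J'$. Thus for every dense $D\subset\mathbb B_\eta$ in $\mathfrak M$, the nodes meeting $D$ are dense in the tree. As $|\mathfrak M|<\mathrm{cov}(\mathcal M)$, through each node there is a branch whose union is $\mathfrak M$-generic. One such branch for each node gives the required filters. ∎

**4.5. Lemma.** *In $V_1$, let $M_1$ be a countable model containing $z$, and let $b\in\mathbb B^{M_1}$. Some $q\in P_{\omega_2}$ forces that $p$ is in the generic filter and that $\dot x=\dot y/J$ for some $M_1$-generic filter $J\subset\mathbb B^{M_1}$ containing $b$.*

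*Proof.* Let $\Gamma_1$ be a guide for $M_1$, $\mathbb B^{M_1}$ and $b$. By recursion on $\xi<\alpha$ we define $q(\gamma_\xi)$ and a $P_{\gamma_\xi+1}$-name for a filter $J(\xi)$. All other coordinates of $q$ are trivial.

Suppose $q\restriction\gamma_\xi$ forces that the earlier filters follow $\Gamma_1$, and so form an $M_1$-generic filter $J_\xi$. In the $P_{\gamma_\xi}$-extension, $M_1[J_\xi]$ is a countable model. By Lemma 3.2, the next iterand $\mathbb A(S_\xi)$ is a cell forcing in this model. Apply Lemma 2.7 to it and to the condition $\Gamma_1(J_\xi)$. Let $q(\gamma_\xi)$ name the resulting condition of $\mathbb Q$, and let $J(\xi)$ name the resulting filter.

Let $G\ni q$ be generic over $V_1$, and let $F_\gamma$ be the function added at coordinate $\gamma$. The filters $J(\xi)$ form an $M_1$-generic filter $J$ containing $b$. It yields filters $K(\xi)$ and $K_\xi$ as in Definition 4.3. By the choice of $q$, we have $s_t\subset F_{\gamma_\xi}$ for all $t\in K(\xi)$.

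We show by induction on $\xi\le\alpha$ that every $r\in N\cap P_{\gamma_\xi}$ with $\tilde r\in K_\xi$ belongs to $G$. Since $K_\xi$ is $M$-generic, this implies that $K_\xi$ is the image of $N\cap G_{\gamma_\xi}$, and that $M[K_\xi]$ is the collapse of $N[G_{\gamma_\xi}]$.

At a limit step the support of $r$ is contained in $N$, so the claim follows from the claim for its initial segments. At a successor step let $\tilde r\in K_{\xi+1}$. The condition $t=r(\gamma_\xi)/G_{\gamma_\xi}$ is hereditarily countable, so it is not moved by the collapse, and $t\in K(\xi)$. By Lemma 2.4(3) in $M[K_\xi]$, the generic function of $K(\xi)$ obeys $t$. This function is part of $F_{\gamma_\xi}$. By Lemma 2.4(3) in $V_1[G_{\gamma_\xi}]$, the condition $t$ lies in the generic filter at coordinate $\gamma_\xi$. Hence $r\in G$.

For $\xi=\alpha$ we conclude that $p\in G$ and $\dot x/G=\dot y/J$. ∎

*Proof of Theorem 0.3.* By Lemma 4.1, only the preservation of witnesses remains. Let $A\in V$ be a witness for $\mathfrak x$ with $\aleph_1\le|A|<\mathrm{add}(\mathcal N)$. The statement $\phi(A)$ is absolute, and $A$ has size $\aleph_1$ in the $P$-extension. Given $p$ and $\dot x$ in $V_1$, we must find $a\in A$ and an extension of $p$ forcing $\theta(\dot x,a)$. Form the parameter $z$ as above. Suppose first that $\theta$ is $\Sigma^1_2$.

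In $V$, there are $b\in\mathbb B$ and $a\in A$ such that $b\Vdash\theta(\dot y,a)$. Suppose not. Take an elementary submodel of a large $H_\chi$ that has size $|A|$, includes $A\cup\omega_1$, and contains $A$, $z$ and the parameters of $\theta$. Let $\mathfrak M$ be its collapse. Lemma 4.4 provides an $\mathfrak M$-generic filter $J$, and $\mathfrak M[J]$ satisfies $\neg\theta(\dot y/J,a)$ for every $a\in A$. By Shoenfield absoluteness the same holds in $V$. This contradicts the choice of $A$.

Fix such $b$ and $a$. Let $M_1$ be the collapse of a countable elementary submodel of $H_\chi^V$ containing $z,b,a$ and the parameters of $\theta$. Apply Lemma 4.5 to $M_1$ and the image of $b$. The resulting condition $q$ is compatible with $p$, and it forces that $\theta(\dot x,a)$ holds in a model $M_1[J]$. Since $\Sigma^1_2$ statements are upward absolute, $q\Vdash\theta(\dot x,a)$.

Now assume LC and let $\theta$ be projective. By theorems of Martin, Steel and Woodin (see [L]), there are trees $U_0,U_1$ that project to the sets defined by $\theta$ and $\neg\theta$ in $V$ and in its extensions by $\mathbb B$ and by $P$. Put these trees into both elementary submodels. The projection of a collapsed tree is contained in the projection of the original tree. This fact for $U_1$ replaces Shoenfield absoluteness, and for $U_0$ it replaces upward absoluteness. ∎

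*Proof of Theorem 0.2.* If $\mathrm{add}(\mathcal N)\le\mathfrak x$ is provable, then so is $\mathrm{OCA}\to\mathfrak x>\aleph_1$, by Lemma 1.1. If it is not provable, then $\aleph_1\le\mathfrak x<\mathrm{add}(\mathcal N)$ is consistent with the theory in question. Set forcing preserves LC, so by Theorem 0.3 the same theory is consistent with OCA and $\mathfrak x=\aleph_1$. ∎

*Proof of Corollary 0.4.* Color the pairs from $2^\omega$ by the parity of $\Delta(x,y)$. This coloring is continuous, and the closure of a homogeneous set is homogeneous and nowhere dense. The least size $\mathfrak x$ of a set not covered by countably many closed homogeneous sets is a tame invariant with Borel $\theta$.

Start with CH and a Luzin set $A$. It has no uncountable homogeneous subset. Force $\mathrm{add}(\mathcal N)=\aleph_2$ by the finite support iteration of amoeba forcing for measure, which has the Knaster property. No uncountable homogeneous subset of $A$ is added. Otherwise there would be uncountably many pairwise compatible conditions forcing distinct points into a set homogeneous in one fixed color, and these points would form an uncountable homogeneous set in the ground model.

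So in the extension $A$ witnesses $\mathfrak x=\aleph_1<\mathrm{add}(\mathcal N)$. Now force with $P$. By Theorem 0.3, OCA holds and $A$ is a set of size $\aleph_1$ that is not a countable union of homogeneous sets. Thus $\mathrm{OCA}_{ARS}$ fails. ∎
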